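# Elliptic Curves of Stable Positive Rank over Global Function Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L/K$ be a finite separable extension of global function fields of odd characteristic. We prove that there are infinitely many non-isotrivial elliptic curves $E/K$ with $E(L)=E(K)\cong\mathbb Z^2$. Nothing is assumed about the Galois group, the ramification, or the size of the constant field. The main step is a simultaneous non-vanishing theorem: under a hypothesis on the $2$-division field, one quadratic twist makes finitely many Artin twists of $L(E,s)$ vanish at $s=1$ to the least order that their root numbers allow.

## 1. Introduction

Let $L/K$ be a finite extension of global fields. The rank stability problem asks for an elliptic curve $E/K$ with $\operatorname{rank}E(L)=\operatorname{rank}E(K)>0$. We solve it for all function fields of odd characteristic.

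**Theorem 1.1.** *Let $L/K$ be a finite separable extension of global function fields of odd characteristic. Then there are elliptic curves $E/K$, with infinitely many distinct non-constant $j$-invariants, such that*
$$E(L)=E(K)\cong\mathbb Z^2\qquad\text{and}\qquad\operatorname{ord}_{s=1}L(E/L,s)=2.$$

A purely inseparable extension does not change the rank, so the equality of ranks holds without separability. By [T1] and [Mi], these curves have finite Tate–Shafarevich group over $L$.

Write $E^\chi$ for the twist of $E$ by a quadratic character $\chi$. We say that $\chi$ is *trivial at* a set of places if it is trivial on their decomposition groups. Theorem 1.1 will be deduced from the following result.

**Theorem 1.2.** *Let $k$ be a global function field of odd characteristic $p$, let $L/k$ be a finite Galois extension, and let $E/k$ be an elliptic curve with*
$$\operatorname{Gal}\big(L\overline{\mathbb F}_p(E[2])/L\overline{\mathbb F}_p\big)\cong S_3.\tag{1.1}$$
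*Let $S$ be a finite set of places. Then there are infinitely many quadratic characters $\chi$, trivial at $S$, such that for every irreducible complex representation $\tau$ of $\operatorname{Gal}(L/k)$,*
$$\operatorname{ord}_{s=1}L(E^\chi\otimes\tau,s)\le\begin{cases}1,&\tau\text{ orthogonal};\\0,&\text{otherwise.}\end{cases}$$

To pass from $L$-functions to points we use two facts about elliptic curves over global function fields. The rank is at most the analytic rank (Tate [T1]), and analytic rank $1$ implies rank $1$ (Qiu [Q]).

The number $2$ in Theorem 1.1 cannot be replaced by $1$. If $L/K$ is biquadratic and all its decomposition groups are cyclic, then every $E/K$ has root number $+1$ over $L$; see [DD] for this argument. We prove nothing in characteristic $2$ or over number fields. Our points come from two signs $-1$ over a subfield of $K$ chosen after $L$ is given, and $\mathbb Q$ has no such subfield.

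Over number fields the problem arose in Poonen's work [P] on Hilbert's tenth problem. Mazur and Rubin [MR] treated cyclic extensions of prime degree, assuming finiteness of Tate–Shafarevich groups. Koymans and Pagano [KP] treated a class of quadratic extensions unconditionally, and Zywina [Z] treated all quadratic extensions; see [ABHS] for abelian varieties. For function fields of characteristic zero, Moret-Bailly [MB] obtained rank-preserving twists by specialization. Over a finite field, the monodromy methods of Katz [Ka] and Ulmer [U] give quadratic twists of small analytic rank after an extension of the constants. We know of no earlier result for arbitrary $L/K$ with a fixed finite constant field.

Comparing Selmer groups on a cube of twists, and governing the top-order term by a Frobenius element, is Smith's idea [Sm]. Families of quadratic twists are also interpolated in recent work on the $2$-converse [BT]; see also [O]. We twist only at places inert in the cubic field of $E$. Such places are invisible to the $2$-descent, a fact used by Chang [C] and in [MR]. Our central extensions are theta groups, which were applied to Selmer groups in [PR] and [MS].

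Section 2 expresses the ranks of many twists through one matrix and outlines the argument. Section 3 contains the lemmas, the main one being a reciprocity law modulo $4$. Both theorems are proved in Section 4.

## 2. Computing the $2$-adic Selmer ranks

Let $k$, $L$, $E$ be as in Theorem 1.2, and let $X/\mathbb F_q$ be the curve of $k$. Enlarge $S$ so that it is nonempty, contains the places that are bad for $E$ or ramified in $L$, and satisfies $\operatorname{Pic}(\mathcal O_S)=0$.

For a finite set $\Sigma\supset S$, let $G_\Sigma$ be the Galois group of the maximal extension unramified outside $\Sigma$. Its cohomology in a finite $2$-primary module is that of the affine curve $\operatorname{Spec}\mathcal O_\Sigma$. This cohomology is finite, vanishes above degree $2$, and has trivial Euler characteristic. We write $G_v$ for the absolute Galois group of $k_v$ and fix a map $G_v\to G_k$. All cochains are continuous.

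Let $T=T_2E$ and $V=T\otimes\mathbb Q_2$. Let $L_\infty$ be the compositum of $L$ with the constant $\mathbb Z_2$-extension of $k$. Call a finite-dimensional $\mathbb Q_2$-representation $U$ of $\operatorname{Gal}(L_\infty/k)$ *admissible* if $\operatorname{Gal}(L_\infty/L)$ acts unipotently. For such $U$,
$$H^i(k_v,V\otimes U)=0\quad\text{for all }v\text{ and }i.\tag{2.1}$$
For $i=0$ this holds because $E$ has finite $2$-primary torsion over each completion of $L$. Local duality and the Euler characteristic formula give the other cases.

Let $j:Y=\operatorname{Spec}\mathcal O_S\to X$ be the inclusion. Let $\mathcal H(U)$ be the generalized $1$-eigenspace of Frobenius on $H^1(Y_{\overline{\mathbb F}_q},V\otimes U)$. By (1.1) there are no geometric invariants, so
$$H^1(G_S,V\otimes U)=\mathcal H(U)^{\mathrm{Fr}}.\tag{2.2}$$
By (2.1), $\mathcal H(U)$ lies in $H^1(X_{\overline{\mathbb F}_q},j_*(V\otimes U))$. Thus it is independent of $S$ and dual to $\mathcal H(U^*)$.

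Fix an isomorphism $\overline{\mathbb Q}_2\cong\mathbb C$. By Grothendieck's formula, $L(E\otimes\tau,s)$ is a polynomial in $q^{-s}$, and
$$\operatorname{ord}_{s=1}L(E\otimes\tau,s)=\dim\mathcal H(\tau).\tag{2.3}$$
All this applies equally to $E^\chi$. We put
$$r(U,\chi):=\dim H^1(G_\Sigma,V\otimes U\otimes\chi),$$
where $\Sigma\supset S$ is any finite set containing the ramification of $\chi$.

Let $\Lambda\subset U$ be a stable lattice, and put $A=T\otimes\Lambda$ and $\bar A=A/2A$. Let $\mathcal P$ be the set of places outside $S$ that split completely in $L$ and in $k(\sqrt{\mathcal O_S^\times})$, and whose Frobenius has order $3$ on $E[2]$. This set is infinite by Chebotarev's theorem. For $v\in\mathcal P$, the eigenvalues of Frobenius on $\bar A$ are primitive cube roots of unity. Hence
$$H^i(k_v,W)=0\quad\text{for all }i\tag{2.4}$$
whenever $W$ is a finite $G_v$-module whose composition factors occur in $\bar A$.

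By class field theory, each $v\in\mathcal P$ has a unique quadratic character $\chi_v$ that is ramified exactly at $v$ and trivial at $S$. Let $P\subset\mathcal P$ be finite and put $\Sigma=S\cup P$. Let $\Gamma\cong\{\pm1\}^P$ be the quotient of $G_\Sigma$ cut out by these characters, and put $R=\mathbb Z_2[\Gamma]$. By (2.4) and the localization sequence,
$$H^i(G_S,\bar A)=H^i(G_\Sigma,\bar A),\qquad H^i(G_S,A)=H^i(G_\Sigma,A).$$

The complex $C^\bullet(G_\Sigma,A\otimes R)$ is perfect over $R$, and its formation commutes with derived base change [FK, Proposition 1.6.5]. The ring $R$ is local. Over its residue field the cohomology lies in degrees $1$ and $2$, with the same dimension $n$ in both. Hence there is a quasi-isomorphism
$$\varphi:\big[R^n\xrightarrow{\ M\ }R^n\big]\longrightarrow C^\bullet(G_\Sigma,A\otimes R),\tag{2.5}$$
with source in degrees $1$ and $2$. For every character $\chi$ of $\Gamma$,
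$$r(U,\chi)=n-\operatorname{rank}\chi(M).\tag{2.6}$$
Let $M_0$ be the value of $M$ at the trivial character. The integer $n$ and the groups $\ker M_0=H^1(G_S,A)$ and $\operatorname{coker}M_0=H^2(G_S,A)$ do not depend on $P$.

We end this section with an outline. Suppose that the ranks are larger than Theorem 1.2 permits. A Chevalley–Warning argument gives a cube of characters on which $M$ is nearly constant, except possibly at one vertex. No rank increases at that vertex. If the offending rank did not drop there, a reciprocity law would force a certain sum of Frobenius symbols to vanish. We have many more symbols than congruences to satisfy, so we can make that sum nonzero.

For Theorem 1.1, we apply Theorem 1.2 over a field $\mathbb F_p(t^2)\subset K$. The function $t$ is chosen so that only two relevant root numbers are $-1$.

## 3. Lemmas

**Lemma 3.1.** *Let $M_0,M_1$ be $n\times n$ matrices over $\mathbb Z_2$. Suppose that $2^c$ kills the torsion of $\operatorname{coker}M_0$, and let $l>c$. Then $\operatorname{rank}(M_0+2^lM_1)\ge\operatorname{rank}M_0$. If equality holds, then*
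$$2^cM_1z\in M_0\mathbb Z_2^n+2^l\mathbb Z_2^n\quad\text{for all }z\in\ker M_0.$$

*Proof.* Choose bases so that $M_0=\begin{pmatrix}D&0\\0&0\end{pmatrix}$ with $2^cD^{-1}$ integral, and write $M_1=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}$. Then $D+2^l\alpha$ is nonsingular and $2^c(D+2^l\alpha)^{-1}$ is integral. This gives the inequality. Equality forces $\delta=2^l\gamma(D+2^l\alpha)^{-1}\beta$, so $2^c\delta\equiv0\pmod{2^l}$. The columns of $2^c\beta$ lie in the image of $D$, and the claim follows. ∎

For a quadratic character $\chi$, write $\chi=(-1)^{e_\chi}$ with $e_\chi$ valued in $\{0,1\}\subset\mathbb Z$. Characters $\chi_1,\dots,\chi_N$ of $\Gamma$ define a ring homomorphism
$$R\longrightarrow R_N:=\mathbb Z_2[t_1,\dots,t_N]/(t_i^2+2t_i),\qquad\gamma\longmapsto\prod_i\big(1+e_{\chi_i}(\gamma)t_i\big).$$
In the image of $f=\sum f_\gamma\gamma$, the coefficient of $t_I=\prod_{i\in I}t_i$ is
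$$f[\chi_i:i\in I]:=\sum_\gamma f_\gamma\prod_{i\in I}e_{\chi_i}(\gamma).\tag{3.1}$$
The next lemma, a form of Chevalley's theorem modulo prime powers (compare [Sc]), lets us kill such coefficients one character at a time.

**Lemma 3.2.** *Let $f_1,\dots,f_s\in R$, and let $\psi_1,\dots,\psi_l$ be characters of $\Gamma$ with $l>sC2^C$. Then the product $\psi$ of some nonempty subfamily of the $\psi_a$ satisfies $f_i[\psi]\equiv0\pmod{2^C}$ for all $i$.*

*Proof.* For $\psi=\prod\psi_a^{x_a}$ with $x\in\{0,1\}^l$, we have
$$e_\psi(\gamma)=\tfrac12\Big(1-\prod_a\big(1-2x_ae_{\psi_a}(\gamma)\big)\Big).$$
So $f_i[\psi]$ is congruent modulo $2^C$ to an integer polynomial $p_i(x)$ of degree at most $C$ without constant term. Put
$$\Phi(x)=\prod_i\binom{p_i(x)-1}{2^C-1}.$$
By Lucas's theorem, $\Phi(x)$ is odd exactly when $2^C$ divides every $p_i(x)$. Since $\deg\Phi<l$, the alternating sum of $\Phi$ over $\{0,1\}^l$ is zero. As $\Phi(0)$ is odd, so is some other value. ∎

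**Lemma 3.3.** *Let $U$ be admissible, and suppose that $z\in H^1(G_S,V\otimes U)$ comes from no proper subrepresentation of $U$. Then there are a stable lattice $\Lambda$ and a lift of $z$ to $H^1(G_S,A)$ whose image in $H^1(G_S,\bar A/W)$ is nonzero for every proper submodule $W\subset\bar A$.*

*Proof.* The group $G_{L_\infty}$ acts trivially on $\Lambda$, and by (1.1) its image spans $\operatorname{End}E[2]$. So every submodule of $\bar A$ has the form $E[2]\otimes(\Lambda'/2\Lambda)$ for a stable lattice $\Lambda'$.

Represent $z$ by a cocycle $f$ with values in some $T\otimes\Lambda_0$. If the lemma fails, we obtain stable lattices $\Lambda_0\supsetneq\Lambda_1\supsetneq\cdots$ for which the compact sets
$$\{a\in T\otimes\Lambda_0:\ f+da\text{ has values in }T\otimes\Lambda_i\}$$
are nonempty. They decrease, so they have a common point. Then $z$ comes from the span of $\bigcap\Lambda_i$, which is a proper subrepresentation. ∎

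**Lemma 3.4.** *Let a finite group $\Delta$ act on a finite $\mathbb F_2$-space $W$, preserving a quadratic form $Q$. Suppose that $\Delta$ has a normal subgroup $\Delta_3$ of order $3$ with $W^{\Delta_3}=0$.*

1. *There is a central extension $\widehat W$ of $W$ by $\{\pm1\}$, with a compatible action of $\Delta$, in which $\hat w^2=(-1)^{Q(w)}$.*
2. *Suppose that $Q$ vanishes on a subspace $W_0$ stable under a subgroup $\Delta'\supset\Delta_3$. Then there is a $\Delta'$-equivariant homomorphic section $W_0\to\widehat W$.*

*Proof.* Central extensions of $W$ by $\{\pm1\}$ are classified by their squaring forms. Thus $\widehat W$ exists, and each element of $\Delta$ lifts to an automorphism of it, uniquely up to $W^*$. The obstruction to an action lies in $H^2(\Delta,W^*)$. The homomorphic sections over $W_0$ form a torsor under $W_0^*$, so the obstruction in (2) lies in $H^1(\Delta',W_0^*)$. Both groups vanish by the Hochschild–Serre spectral sequence for $\Delta_3$. ∎

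The commutator in $\widehat W$ is given by the polar form of $Q$.

We now set up the reciprocity law. Let $\Sigma=S\sqcup P_1\sqcup P_2$ be finite, let $G=G_\Sigma$, and let $m=2c+2$ with $c\ge0$. Suppose that we have the following data.

- A finite free $\mathbb Z/2^m$-module $B$ with a $G$-action.
- An equivariant quadratic form $Q:B\to\mathbb Z/2^m(1)$ with polar form $b$, and a submodule $B_0$ on which $Q$ vanishes.
- A central extension $\widehat B$ of $B/2B$ by $\{\pm1\}$, with squaring form $Q\bmod2$ and a compatible $G$-action, and an equivariant homomorphic section over the image of $B_0$.
- A quadratic character $\psi=(-1)^e$ of $G$.

For a cochain $f$, put $(e\cdot f)(g,\dots)=e(g)\,gf(\dots)$. The differential for the action twisted by $\psi$ is then $d^\psi f=df-2e\cdot f$.

**Lemma 3.5 (Reciprocity law).** *Let $x\in Z^1(G,B)$, and let $\hat x\in Z^1(G,\widehat B)$ lift $x\bmod2$. Let $u\in C^1(G,B)$ be such that $a:=d^\psi u-e\cdot x$ has values in $B_0$. Assume the following.*

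1. *We have $2^ca=d^\psi w$ for some $w\in C^1(G,B_0)$.*
2. *The character $\psi$ is trivial at $S\cup P_1$.*
3. *For $v\in S$, we have $u(G_v)\subset B_0$ and $2^cH^1(k_v,B_0)=0$.*
4. *For $v\in P_1\cup P_2$, every $G_v$-subquotient of $B$ has trivial cohomology.*
5. *For $v\in P_2$, the element $-1$ is a square in $k_v$, and the Galois group $D_v$ of the unramified cubic extension of $k_v$ acts trivially on $B/4B$ and on $\widehat B$.*

*Then for $v\in P_2$ the restriction of $\hat x$ to $D_v$ is a quadratic character $\hat x_v$, and*
$$\sum_{v\in P_2}\operatorname{inv}\big(\psi|_{D_v}\cup\hat x_v\big)=0.$$

*Proof.* For $B$-valued cochains, let $f\cup f'$ be the cup product formed with $b$, where $G$ acts on the second factor through the twisted action. If $f$ has degree $1$, then
$$d^\psi(f\cup f')=df\cup f'-f\cup d^\psi f',\qquad d(f\cup f')=d^\psi f\cup f'-f\cup d^\psi f'.$$
Since $e(gh)=e(g)+\psi(g)e(h)$, we have $d^\psi a=0$. Put $y=x+2u$, so that $d^\psi y=2a$. As $b$ vanishes on $B_0\times B_0$,
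$$d(y\cup f')=-y\cup d^\psi f'\quad\text{for every }B_0\text{-valued }f'.\tag{3.2}$$
In particular $y\cup a$ is a $3$-cocycle, so $y\cup a=d\theta$ for some $\theta$.

For each $v\in\Sigma$ choose $\alpha_v\in C^1(G_v,B_0)$ with $d^\psi\alpha_v=a$. For $v\in S$ we take $\alpha_v=u|_{G_v}$, and at the other places we use (4). By (3.2), $\theta+y\cup\alpha_v$ is a local cocycle. Put
$$\mathcal I=\sum_{v\in\Sigma}\operatorname{inv}_v(\theta+y\cup\alpha_v)\in\mathbb Z/2^m.$$
We evaluate $\mathcal I$ modulo $4$ in two ways.

First, $2^c\theta+y\cup w$ is a global cocycle, so its invariants sum to zero. Hence
$$2^c\mathcal I=\sum_v\operatorname{inv}_v\big(y\cup(2^c\alpha_v-w)\big).$$
By (3) and (4), the class of the local cocycle $2^c\alpha_v-w$ is killed by $2^c$. Thus $2^{2c}\mathcal I=0$, that is,
$$\mathcal I\equiv0\pmod4.\tag{3.3}$$

Second, by global reciprocity, $\mathcal I\bmod4$ may be computed from any primitive of $y\cup a$ modulo $4$. We construct one. Put
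$$\nu(g,h)=e(g)\big(Q(x_{gh})-Q(x_g)\big),\qquad\eta=\nu-x\cup u.$$
The cocycle relations for $e$ and $x$ give
$$\begin{aligned}d^\psi\nu(g,h,l)&=\psi(g)e(h)\big[gQ(x_{hl})-gQ(x_h)-Q(x_{ghl})+Q(x_{gh})\big]\\&=-\psi(g)e(h)\,b(x_g,ghx_l).\end{aligned}$$
Thus $d^\psi\nu=-x\cup(e\cdot x)$, and so $d^\psi\eta=x\cup a$. It follows that
$$y\cup a=d\eta+2(u\cup a-e\cdot\eta).\tag{3.4}$$

Choose lifts $\hat u_g\in\widehat B$ of $u_g$, and let $\hat a_{g,h}$ be the image of $a(g,h)$ under the given section. Define $\xi\in C^2(G,\mathbb F_2)$ by
$$\hat u_g\cdot g\hat u_h\cdot(g\hat x_h)^{e(g)}=(-1)^{\xi(g,h)}\,\hat a_{g,h}\,\hat u_{gh}.\tag{3.5}$$
Other lifts change $\xi$ by a coboundary. Consider the product
$$\hat u_g\cdot g\hat u_h\cdot gh\hat u_l\cdot(gh\hat x_l)^{e(h)}\cdot(g\hat x_{hl})^{e(g)}.$$
Apply (3.5) to $(h,l)$, move $g\hat a_{h,l}$ to the left, and apply (3.5) to $(g,hl)$. The product becomes
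$$(-1)^{\xi(h,l)+\xi(g,hl)+(u\cup a)(g,h,l)}\ g\hat a_{h,l}\cdot\hat a_{g,hl}\cdot\hat u_{ghl}.$$
Alternatively, write $g\hat x_{hl}=g\hat x_h\cdot gh\hat x_l$, move $(g\hat x_h)^{e(g)}$ two places to the left, and combine the powers of $gh\hat x_l$. This introduces a sign with exponent
$$e(g)\Big[b(x_h,hu_l)+e(h)\big(b(x_h,hx_l)+Q(x_l)\big)\Big]\equiv(e\cdot\eta)(g,h,l)\pmod2.$$
Applying (3.5) to $(g,h)$ and $(gh,l)$, the product now becomes
$$(-1)^{\xi(g,h)+\xi(gh,l)+(e\cdot\eta)(g,h,l)}\ \hat a_{g,h}\cdot\hat a_{gh,l}\cdot\hat u_{ghl}.$$
Since $\hat a$ is a cocycle, comparison gives $d\xi\equiv u\cup a+e\cdot\eta\pmod2$. By (3.4), $\eta+2\xi$ is the required primitive.

It remains to compute the local terms. Fix $v$, put $u'=u-\alpha_v$, and choose lifts $\hat u'_g$ on $G_v$. We have $d^\psi u'=e\cdot x$. Define $\xi'$ by
$$\hat u'_g\cdot g\hat u'_h\cdot(g\hat x_h)^{e(g)}=(-1)^{\xi'(g,h)}\hat u'_{gh}.$$
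Let $\hat\alpha_v$ be the image of $\alpha_v$ under the section. With the lifts $\hat u=\hat\alpha_v\hat u'$, formula (3.5) gives $\xi=\xi'+u\cup\alpha_v$. So modulo $4$ the local cocycle $\eta+2\xi+y\cup\alpha_v$ is cohomologous to
$$\nu-x\cup u'+2\xi'.\tag{3.6}$$

Suppose that $v\in S\cup P_1$. Then $e=0$ on $G_v$, so $\nu=0$. Moreover $u'$ is a coboundary: it is zero for $v\in S$, and (4) applies for $v\in P_1$. Taking $\hat u'$ to be a coboundary as well gives $\xi'=0$. Hence the class of (3.6) is trivial.

Suppose that $v\in P_2$. By (4), $x_g=gx_0-x_0$ on $G_v$ for some $x_0\in B$. By (5), $x\equiv0\pmod4$ on $D_v$. Thus $\hat x_v$ is a quadratic character, and (3.6) restricts to $2\xi'$ on $D_v$.

Modulo $2$, the map $g\mapsto u'_g-e(g)gx_0$ is a cocycle on $G_v$. It is therefore a coboundary and vanishes on $D_v$. So on $D_v$ we may take $\hat u'_g=\hat x_0^{\,e(g)}$, where $\hat x_0$ lifts $x_0$. This gives
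$$[\xi']=Q(x_0)\,\psi\cup\psi+\psi\cup\hat x_v\quad\text{in }H^2(D_v,\mathbb F_2).$$
The first term vanishes because $-1$ is a square. Restriction to $D_v$ multiplies invariants by the unit $3$, so (3.3) gives the lemma. ∎

The last two lemmas are needed only for Theorem 1.1. The first is a well-known device going back to Abhyankar; see [Ke].

**Lemma 3.6.** *Let $L/K$ be a finite separable extension of global function fields of characteristic $p$. There is $t\in K$ such that $L/\mathbb F_p(t)$ is separable and unramified outside $t=1$.*

*Proof.* Take a separating element $t'\in K$. The branch points of $L/\mathbb F_p(t')$ lie in $\mathbb P^1(\mathbb F_{p^a})$ for some $a$. Put $t''=t'^{\,p^a}-t'$. Then $L/\mathbb F_p(t'')$ is unramified outside $0$ and $\infty$. The function $t'''=t''^{\,p}+1/t''$ sends these two points to $\infty$ and is unramified elsewhere. Take $t=1+1/t'''$. ∎

Let $\mathfrak n_E$ be the conductor of $E$, and let $w$ denote the root number. If $\tau$ is a self-dual Artin representation, unramified at the bad places of $E$, then
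$$w(E\otimes\tau)=w(E)^{\dim\tau}\det\tau(\mathfrak n_E).\tag{3.7}$$
This follows from the formulas for unramified twists and duals in [T2, §3.4], together with $\prod_v\det\tau_v(-1)=1$.

Now take $k=\mathbb F_p(t^2)$, and let $S_0$ consist of the places $t^2=0,1,\infty$. Let $\delta$ and $\varepsilon$ be the characters of $\mathbb F_p(t)/k$ and $\mathbb F_{p^2}k/k$.

**Lemma 3.7.** *There are curves $E/k$, with infinitely many distinct non-constant $j$-invariants, such that:*

1. *$E$ has good reduction at $S_0$ and multiplicative reduction at some place;*
2. *(1.1) holds for every finite Galois extension $L/k$ unramified outside $S_0$;*
3. *$w(E)=-1$, $\delta(\mathfrak n_E)=1$ and $\varepsilon(\mathfrak n_E)=-1$.*

*These properties are preserved by a quadratic twist that is trivial at $S_0$ and at the bad places.*

*Proof.* Choose distinct places $v_1,\dots,v_6\notin S_0$ such that $(\delta,\varepsilon)$ takes all four values on $v_1,\dots,v_4$. By weak approximation, choose a monic cubic $f$ that has separable reduction at $S_0$, has irreducible reduction at $v_6$, and is close to $x^3+x^2+\pi_i$ at $v_i$ for $i\le5$. Here $\pi_i$ is a uniformizer.

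The curve $E_0:y^2=f(x)$ has type $\mathrm I_1$ at $v_1,\dots,v_5$, and $f$ has Galois group $S_3$. The group in (1.1) is a normal subgroup of $S_3$ containing the inertia at $v_5$, which is generated by a transposition. So (1) and (2) hold.

Choose $i\le4$ such that $(\delta,\varepsilon)(\mathfrak n_{E_0}+v_i)=(1,-1)$. Twist by a character that is ramified at $v_i$ and trivial at $S_0$ and the other bad places. The new conductor is $\mathfrak n_{E_0}+v_i$ plus twice a divisor.

If the root number is now $+1$, twist again by a character that is unramified and nontrivial at $v_5$, and trivial at $S_0$ and the other bad places. By (3.7) this changes the sign, and it changes the conductor by twice a divisor. This gives (3), and the same reasoning proves the last assertion. Finally, $j$ has a pole at $v_5$, and there are infinitely many choices of $v_5$. ∎

## 4. Proof

We return to the notation of Section 2 and first prove that a rank can be lowered.

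**Proposition 4.1.** *Let $\mathcal U$ be a finite set of admissible representations, and let $U\in\mathcal U$. Suppose that $U$ has a nonzero invariant alternating form $\omega$, and that some $z\in H^1(G_S,V\otimes U)$ comes from no proper subrepresentation. Then there is a quadratic character $\chi$, trivial at $S$, such that*
$$r(U,\chi)<r(U,1)\quad\text{and}\quad r(U',\chi)\le r(U',1)\ \text{ for all }U'\in\mathcal U.$$

*Proof.* Fix a stable lattice in each member of $\mathcal U$. For $U$, take the lattice $\Lambda$ and the lift of $z$ from Lemma 3.3. The symbols $A$, $M$ and $\varphi$ will refer to this lattice.

Scale $\omega$ so that it is integral on $\Lambda$ and nonzero modulo $2$. Its tensor product with the Weil pairing is an equivariant symmetric form $b:A\times A\to\mathbb Z_2(1)$. This form is nonzero modulo $2$, and $b(a,a)$ is always even.

**The constants.** Choose $c$ so that $2^c$ kills the torsion of $H^2(G_S,T\otimes\Lambda')$ for each of our lattices $\Lambda'$. By (2.1), we may also require that $2^c$ kills $H^1(k_v,A/2^lA)$ for all $v\in S$ and all $l$. Put
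$$m=2c+2,\qquad C=2m+1.$$
For $v\in S$ the group $Z^1(G_v,A/2^mA)$ is finite. So there is a finite set $\Theta_v\subset G_v$ on which no nonzero cocycle vanishes identically. With $n_{U'}$ the matrix size in (2.5) for $U'$, put
$$s=\sum_{U'\in\mathcal U}n_{U'}^2+\operatorname{rank}A\cdot\sum_{v\in S}|\Theta_v|.$$
Choose $N$ so large that
$$\binom Nm>sC2^C\sum_{i<m}\binom Ni.\tag{4.1}$$

**The places.** Let $P_1\subset\mathcal P$ be a disjoint union of finite sets $P^{(1)},\dots,P^{(N)}$, each with more than $2^NsC2^C$ elements. Let $F'$ be the compositum of $L$, the splitting field of $\Lambda/2\Lambda$, and $k(\sqrt{\mathcal O_{S\cup P_1}^\times})$. It is a $2$-extension of $L$. By Kummer theory, it splits $\chi_v$ for every $v\in P_1$.

Put $F=F'(E[2])$ and $\Delta=\operatorname{Gal}(F/k)$. The group $\operatorname{Gal}(F/F')\subset S_3$ has a unique subgroup $\Delta_3$ of order $3$. It is normal in $\Delta$ and has no nonzero fixed vector in $\bar A$.

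Starting from $F$, pass twice to the maximal elementary abelian $2$-extension unramified outside $S\cup P_1$, and call the result $\Omega$. It is finite and Galois over $k$. Let $\mathcal K$ be the commutator subgroup of $\operatorname{Gal}(\Omega/F)$. The action on $A/4A$ factors through $\operatorname{Gal}(\Omega/k)$ and is trivial on $\mathcal K$.

Fix $g_0\in\operatorname{Gal}(\Omega/L)$ of order $3$. For each $\kappa\in\mathcal K$, choose a place $v_\kappa\notin S\cup P_1$ with Frobenius $g_0\kappa$. We take these places distinct and call their set $P_2$. They lie in $\mathcal P$ and split completely in $F'$. Applying the construction of $\chi_v$ with $S\cup P_1$ in place of $S$, we see that each $\chi_{v_\kappa}$ is trivial at $S\cup P_1$.

Take $P=P_1\cup P_2$ and $G=G_{S\cup P}$, and form (2.5) for each lattice. Regard $z$ as a vector in $\ker M_0\subset R^n$, and put
$$Z=\varphi(z)\in C^1(G,A\otimes R),\qquad\text{so that}\qquad dZ=\varphi(Mz).\tag{4.2}$$
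Let $\mathcal F$ be the list of the entries of all the matrices, together with the coordinates of $Z(g)$ for $g\in\Theta_v$ and $v\in S$. It consists of $s$ elements of $R$.

**The first $N$ characters.** Apply Lemma 3.2 successively to $P^{(1)},\dots,P^{(N)}$. At each step there are at most $2^Ns$ congruences of the shape (3.1). We obtain nontrivial characters $\chi_i$, each a product of some $\chi_v$ with $v\in P^{(i)}$, such that
$$f[\chi_i:i\in I]\equiv0\pmod{2^C}\quad\text{for }f\in\mathcal F\text{ and }\emptyset\ne I\subset\{1,\dots,N\}.\tag{4.3}$$

By (4.2) and (4.3), the image $\mathbf x$ of $Z$ in $C^1(G,A\otimes R_N/2^m)$ is a cocycle. For $v\in S$, the group $G_v$ acts trivially on $R_N$, so each coefficient of $\mathbf x|_{G_v}$ is a cocycle. The choice of $\Theta_v$ then gives
$$\mathbf x(G_v)\subset(A/2^mA)\otimes1\qquad(v\in S).\tag{4.4}$$

Let $\bar{\mathbf x}=\mathbf x\bmod2$, and let $G_1\subset G$ be the subgroup fixing $F$. We claim that
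$$\bar{\mathbf x}(G_1)=\bar A\otimes R_N.\tag{4.5}$$
The left side is a $G$-submodule. It is also an $R_N$-submodule, because inertia at a place ramified in $\chi_i$ acts through $1+t_i$.

Let $W$ be its image in $\bar A$. The image of $z$ in $H^1(G,\bar A/W)$ is inflated from $H^1(\Delta,\bar A/W)$, which vanishes because of $\Delta_3$. By Lemma 3.3, $W=\bar A$. Nakayama's lemma now gives (4.5).

**The symbols.** Let $J\subset\{1,\dots,N\}$ have $m$ elements. Put
$$R_J=R_N/(t_i:i\notin J),\qquad B_J=A\otimes R_J/2^m.$$
Extend $b$ bilinearly over $R_J$, and let $Q_J(\beta)$ be the coefficient of $t_J$ in $\frac12b(\beta,\beta)$. This defines a quadratic form on $B_J$, and it is equivariant because $(1+t_i)^2=1$. It vanishes on $(A/2^mA)\otimes1$. It also vanishes on $t_JB_J$, because $t_J^2=(-2)^mt_J$. Lemma 3.4 gives a central extension $\widehat B_J$ with an action of $\Delta$, and an equivariant section over the image of $t_JB_J$.

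Let $x^J\in Z^1(G,B_J)$ be the image of $\mathbf x$. By (2.4), its reduction modulo $2$ is unramified at $P_2$. We show that this reduction lifts to a cocycle
$$\hat x^J\in Z^1(G_{S\cup P_1},\widehat B_J).$$
The obstruction lies in $H^2(G_{S\cup P_1},\{\pm1\})$. Since the Picard group is zero, this group injects into the sum of the local Brauer groups at $S\cup P_1$. At $v\in P_1$ the cocycle is a coboundary, so it lifts. At $v\in S$ it lifts by (4.4) and Lemma 3.4(2), with $W_0=\bar A\otimes1$ and $\Delta'=\bigcap\ker\chi_i$. Hence $\hat x^J$ exists.

On $G_1$ the cocycle $\hat x^J$ is a homomorphism, so $\hat x^J$ factors through $\operatorname{Gal}(\Omega/k)$. On $\mathcal K$ it takes central values, say $(-1)^{\lambda_J}$. The homomorphism $\lambda_J:\mathcal K\to\mathbb F_2$ is invariant under conjugation by $\operatorname{Gal}(\Omega/k)$. As $g_0^3=1$, the element $(g_0\kappa)^3$ is a product of three conjugates of $\kappa$. Hence
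$$\lambda_J\big((g_0\kappa)^3\big)=\lambda_J(\kappa).\tag{4.6}$$

For $g,h\in G_1$, the value $\lambda_J([g,h])$ is the coefficient of $t_J$ in $b(\bar{\mathbf x}_g,\bar{\mathbf x}_h)$. Choose $a_1,a_2\in\bar A$ with $b(a_1,a_2)=1$. By (4.5), there are $g,h\in G_1$ with $\bar{\mathbf x}_g=a_1$ and $\bar{\mathbf x}_h=a_2t_J$. Their commutator $\kappa_J\in\mathcal K$ satisfies
$$\lambda_{J'}(\kappa_J)=\begin{cases}1,&J'=J;\\0,&J'\ne J.\end{cases}\tag{4.7}$$

**The last character.** By (4.1) and Lemma 3.2, some nonempty product $\psi$ of the $\binom Nm$ characters $\chi_{v_{\kappa_J}}$ satisfies
$$f[\psi,\ \chi_i:i\in I]\equiv0\pmod{2^C}\quad\text{for }f\in\mathcal F\text{ and }|I|<m.\tag{4.8}$$
Fix a set $J$ whose character occurs in $\psi$, and put
$$\chi=\psi\prod_{i\in J}\chi_i.$$

Attach a variable $t_0$ to $\psi$, and let $\pi:R\to R_J[t_0]/(t_0^2+2t_0)$ be the resulting homomorphism. By (4.3) and (4.8), there is a matrix $M_*$ over $\mathbb Z_2$ with
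$$\pi(M)\equiv M_0+M_*t_Jt_0\pmod{2^C}.\tag{4.9}$$
Setting all the variables equal to $-2$ gives
$$\chi(M)\equiv M_0+(-2)^{m+1}M_*\pmod{2^{2m+1}}.$$
The same holds for the other matrices. By (2.6) and Lemma 3.1, no rank increases.

Suppose that $r(U,\chi)=r(U,1)$. Then Lemma 3.1 gives
$$2^cM_*z\in\chi(M)\mathbb Z_2^n+2^m\mathbb Z_2^n.\tag{4.10}$$
We apply Lemma 3.5 with $B=B_J$ and $B_0=t_JB_J$. Modulo $2^m$, write $\pi(Z)=x-ut_0$, where $x=x^J$ and $u\in C^1(G,B)$. Then
$$d\pi(Z)=-at_0,\qquad a=d^\psi u-e_\psi\cdot x.$$
Comparing with (4.2) and (4.9), we find
$$a=-t_J\,\varphi_\chi(M_*z),$$
where $\varphi_\chi$ is the specialization of $\varphi$ at $\chi$. Thus $a$ has values in $B_0$.

Multiplication by $t_J$ identifies $(A/2^mA)\otimes\chi$ with $B_0\otimes\psi$. Since $\varphi_\chi$ is a chain map, (4.10) gives hypothesis (1) of Lemma 3.5. Hypothesis (2) holds by construction, and (4) is (2.4).

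For $v\in S$, every coefficient of $\pi(Z)|_{G_v}$ other than that of $t_Jt_0$ is a cocycle modulo $2^m$. By (4.8) and the choice of $\Theta_v$, we get $u(G_v)\subset B_0$. With the choice of $c$, this is (3).

For $v=v_\kappa$, the group $D_v$ acts through $(g_0\kappa)^3\in\mathcal K$. Also $v$ splits completely in $F'$, which contains $\sqrt{-1}$. This gives (5).

By (4.6), the character $\hat x^J_v$ at $v=v_\kappa$ is unramified and sends Frobenius to $(-1)^{\lambda_J(\kappa)}$. So Lemma 3.5 says that
$$\sum_{\kappa:\ \psi\text{ is ramified at }v_\kappa}\lambda_J(\kappa)=0.$$
By (4.7) this sum is $1$. This contradiction proves the proposition. ∎

*Proof of Theorem 1.2.* Let $\rho$ run over the irreducible $\mathbb Q_2$-representations of $\operatorname{Gal}(L/k)$. Put $\rho^{(2)}=\rho\otimes\mathbb Q_2^2$, where the Frobenius of the constant field acts on $\mathbb Q_2^2$ by $\begin{pmatrix}1&1\\0&1\end{pmatrix}$. Among the quadratic characters trivial at $S$, choose $\chi$ minimizing
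$$\sum_\rho\big(r(\rho,\chi)+r(\rho^{(2)},\chi)\big).$$
Replace $E$ by $E^\chi$ and enlarge $S$ accordingly. By minimality, the hypotheses of Proposition 4.1 cannot hold for any $U$ isomorphic to $\rho$, $\rho\oplus\rho^*$ or $\rho^{(2)}$.

Suppose that $\mathcal H(\rho)\ne0$, and fix $0\ne x\in H^1(G_S,V\otimes\rho)$. By duality, $H^1(G_S,V\otimes\rho^*)\ne0$. Let $y$ be any nonzero element of it, and let $U\subset\rho\oplus\rho^*$ be a minimal subrepresentation from which $(x,y)$ comes. Then $U$ is either the whole space or the graph of an isomorphism $\phi:\rho\to\rho^*$ with $y=\phi(x)$. The standard alternating form on $\rho\oplus\rho^*$ must vanish on $U$. So $U$ is a graph and $\phi$ is symmetric.

The map $\phi\mapsto\phi(x)$ from $\operatorname{Hom}_{G_k}(\rho,\rho^*)$ to $H^1(G_S,V\otimes\rho^*)$ is injective by Schur's lemma. We have just shown that it is bijective, and that every invariant bilinear form on $\rho$ is symmetric. Hence $\rho\otimes\overline{\mathbb Q}_2$ is a sum of distinct orthogonal irreducible representations $\tau$, and their number is $r(\rho,1)$. They are conjugate over $\mathbb Q_2$, so $\dim\mathcal H(\tau)^{\mathrm{Fr}}=1$ for each of them.

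Suppose next that Frobenius acts nontrivially on $\mathcal H(\rho)$. By (2.2), a Jordan block gives a class in $H^1(G_S,V\otimes\rho^{(2)})$ with nonzero image under $\rho^{(2)}\to\rho$. This extension of $\rho$ by $\rho$ does not split, even over $L$. So the class comes from no proper subrepresentation. But $\rho^{(2)}$ has the invariant alternating form $\phi\otimes\det$, which is a contradiction. The required bounds now follow from (2.3).

Finally, apply Lemma 3.2 to the entries of the matrices (2.5) for all $\rho$ and $\rho^{(2)}$. By Lemma 3.1, every sufficiently large finite subset of $\mathcal P$ supports a nontrivial character that increases none of these ranks. So there are infinitely many minimizing characters. ∎

*Proof of Theorem 1.1.* Take $t$ from Lemma 3.6. Put $K_1=\mathbb F_p(t)$ and $k=\mathbb F_p(t^2)$. Let $L_1$ be the Galois closure of $L$ over $K_1$, and let $L_2$ be that of $L_1$ over $k$. Then $L_1/K_1$ is unramified outside $t=1$, and $L_2/k$ is unramified outside $S_0$. Since $K_1\subset K\subset L\subset L_1$, it suffices to treat $L_1/K_1$.

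Take a curve from Lemma 3.7, and apply Theorem 1.2 to $L_2/k$ with $S$ containing $S_0$ and the bad places. Let $E$ be one of the infinitely many resulting twists. It still has the properties in Lemma 3.7. By (3.7),
$$w(E)=w(E^\delta)=-1,\qquad w(E^\varepsilon)=w(E^{\varepsilon\delta})=+1.$$
Hence $E$ and $E^\delta$ have analytic rank $1$ over $k$, while $E^\varepsilon$ and $E^{\varepsilon\delta}$ have even analytic rank. Over $K_1$, the curve $E$ has root number $+1$, good reduction at $t=1$, and conductor of even degree.

We have
$$L(E/L_1,s)=\prod_\sigma L\big(E\otimes\operatorname{Ind}_{K_1}^k\sigma,s\big)^{\dim\sigma},$$
where $\sigma$ runs over the irreducible representations of $\operatorname{Gal}(L_1/K_1)$. The trivial representation contributes a zero of order $2$. We show that no other factor vanishes at $s=1$.

Suppose that $\sigma\ne1$ is unramified at $t=1$. Then it is a character of a constant extension, and we may view it as one over $k$. Its induction is $\sigma\oplus\sigma\delta$. If $\sigma\ne\varepsilon$, neither summand is orthogonal. If $\sigma=\varepsilon$, both give root number $+1$. In either case Theorem 1.2 gives non-vanishing.

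Suppose that $\sigma$ is ramified at $t=1$. Its conjugate under $t\mapsto-t$ is unramified there, so this conjugate is isomorphic to neither $\sigma$ nor $\sigma^*$. Hence $\operatorname{Ind}\sigma$ is irreducible, and it is self-dual only if $\sigma$ is. If $\sigma$ is not self-dual, Theorem 1.2 gives non-vanishing at once.

If $\sigma$ is self-dual, then $\det\sigma$ has order at most $2$ and is unramified outside one rational place. As $p$ is odd, it comes from the constant field. So it is trivial on the conductor of $E/K_1$, which has even degree. Formula (3.7) over $K_1$ gives root number $+1$. The order of vanishing is thus even and at most $1$, so it is $0$.

We conclude that $\operatorname{ord}_{s=1}L(E/L_1,s)=2$. By the theorems of Qiu and Tate,
$$2=\operatorname{rank}E(k)+\operatorname{rank}E^\delta(k)=\operatorname{rank}E(K_1)\le\operatorname{rank}E(L_1)\le2.$$

It remains to remove the torsion. By (1.1), $E(L_1)[2]=0$. All our twists become isomorphic over a completion of $L_1$ at a multiplicative place, where the torsion is finite, say of order $n$. Suppose that the twist by $\chi$ has a nontrivial $L_1$-point of odd order. Then $G_{L_1}$ acts through $\chi$ on a nonzero $n$-torsion point of odd order of the original curve. This happens for only finitely many $\chi$.

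For every other twist, $E(L_1)\cong\mathbb Z^2$. The group $\operatorname{Gal}(L_1/K_1)$ fixes a subgroup of finite index, so it acts trivially, and $E(L_1)=E(K_1)$. Lemma 3.7 supplies infinitely many $j$-invariants. ∎
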